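\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=90pt]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\sm}{\mathsf m}
\newcommand{\sa}{\mathsf a}
\newcommand{\sy}{\mathsf y}
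\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\begin{document}

\title[Self-affine sets with multiple covering]{Self-Affine Sets with Multiple Covering:\\ Hausdorff Measure and Projections in Every Direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a multiple covering principle for the action of a typical affine iterated function system on hyperplanes. It implies that, for any irreducible dominated tuple of $2\times2$ matrices with norms below $1/2$ and affinity dimension $s\in(1,2)$, almost every strongly separated attractor has positive and finite $s$-dimensional Hausdorff measure, and has Assouad dimension $s$. In all dimensions, for strongly irreducible proximal tuples with norms below $1/2$ and $s>1$, almost every attractor has the following stable property: its projection onto \emph{every} line contains an interval.
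\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix contractions $T_1,\dots,T_m\in\mathrm{GL}(d,\R)$. A vector $a=(a_1,\dots,a_m)\in\R^{md}$ determines the maps $f_i(z)=T_iz+a_i$ and their \emph{self-affine set}, the non-empty compact set with
\[
K_a=f_1(K_a)\cup\dots\cup f_m(K_a).
\]
The system is \emph{strongly separated} if this union is disjoint.

The expected dimension of $K_a$ is the \emph{affinity dimension} $s$ of the tuple. Write $T_w=T_{w_1}\cdots T_{w_n}$, and let $\alpha_1\ge\alpha_2\ge\cdots$ denote singular values. The inequality $s>1$ means that $\sum_{|w|=n}\|T_w\|$ grows exponentially, and a value $s\in(1,2)$ is characterised by
\[
\lim_{n\to\infty}\Big(\sum_{|w|=n}\alpha_1(T_w)\alpha_2(T_w)^{s-1}\Big)^{1/n}=1 .
\]
Falconer \cite{Fa} and Solomyak \cite{So} proved that $\dim_HK_a=\min\{s,d\}$ for Lebesgue almost every $a$, provided that
\begin{equation}\label{eq:half}
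\tau:=\max_i\|T_i\|<1/2 .
\end{equation}
The dimension is now also known under explicit irreducibility and separation hypotheses \cite{BHR,LPZ}.

Much less is known about the measure. Strongly separated self-similar sets have positive and finite Hausdorff measure \cite{Hu}, whereas most Bedford--McMullen carpets do not \cite{Pe}. The dimension theorems leave open the following problem: \emph{does a typical separated self-affine set have positive and finite Hausdorff measure in its dimension?} A companion problem asks for its Assouad dimension $\dim_A$; see \cite[Chapter 17]{Fr}.

Both problems have been studied mainly for dominated planar systems. A tuple in $\mathrm{GL}(2,\R)$ is \emph{dominated} if some non-empty finite union $\Theta$ of closed arcs, not the whole projective line, is mapped into its interior by every transpose $T_i^*$. Equivalently, $\alpha_2(T_w)/\alpha_1(T_w)$ decays exponentially in $|w|$ \cite{ABY,BG}. For sets of dimension less than one, B\'ar\'any, K\"aenm\"aki and Yu \cite{BKY} characterised positivity of the measure. For $s>1$, B\'ar\'any \cite{Ba} showed that positivity is equivalent to boundedness of the densities of the projections of the natural measure in every Furstenberg direction, and that it implies $\dim_AK_a=s$. He verified this criterion for certain reducible families. To our knowledge it had not been verified for any irreducible dominated tuple. We solve both problems for all such tuples in the setting of Falconer and Solomyak.

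\begin{theoremain}\label{thm:A}
Let $T_1,\dots,T_m\in\mathrm{GL}(2,\R)$ be dominated, have no common invariant line, and satisfy \eqref{eq:half} and $1<s<2$. For almost every $a$ for which the system is strongly separated,
\[
0<\cH^s(K_a)<\infty\qquad\text{and}\qquad\dim_AK_a=s .
\]
Moreover, for almost every $a$, separated or not, $\cH^{s-1}(K_a\cap\ell)$ is bounded uniformly over all lines $\ell$ with normal direction in $\Theta$.
\end{theoremain}

The hypotheses define a non-empty open set of systems. For instance, take three generic positive matrices close to $\frac25\mathrm{Id}$, with translations as in the Sierpi\'nski triangle. No lower bound on the strength of domination or on $s-1$ is required. Some genericity is needed, since irreducible dominated separated sets with $\dim_A>s$ exist \cite{BKY}. Theorem~\ref{thm:A} does not address non-dominated tuples or higher dimensions; see Section~\ref{sec:questions}.

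\medskip

One step of the proof has a parallel in the work of Nassiri, Rajabzadeh and Reshadat \cite{NRR} on linear cocycles. They show that a covering condition, which keeps one itinerary bounded, upgrades itself to a \emph{multiple} covering, and that the resulting branching gives the bounded orbits positive entropy. We adapt their terminology to the action of the maps $f_i^{-1}$ on affine hyperplanes. A hyperplane meets $K_a$ exactly when it has a bounded itinerary. No open covering is available at the outset, but $s>1$ provides a covering on average, and this too upgrades itself.

\begin{theoremain}[Multiple covering principle]\label{thm:B}
Every admissible system satisfies the multiple covering condition for almost every $a$.
\end{theoremain}

An \emph{admissible system} (Definition~\ref{def:adm}) is a dominated system in $\R^d$ with a set $\Theta$ of directions and suitable weights. The weights define a projected measure $\mu_{a,\theta}$ on $\R$ for each $\theta\in\Theta$. The \emph{multiple covering condition} (Definition~\ref{def:mc}) says that every large family of bounded itineraries branches at most times, and that the branches respond independently to changes of $a$. We use the entropy of this branching as a source of smoothness.

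\begin{theoremain}\label{thm:C}
For every admissible system and almost every $a$, all the measures $\mu_{a,\theta}$, $\theta\in\Theta$, have densities $\phi(a,\theta,x)$, and these are jointly H\"older continuous in $(\theta,x)$.
\end{theoremain}

The Fourier method of \cite{PS,FF,Ba} gives continuous densities only when the Sobolev dimension exceeds twice the dimension of the target. Theorem~\ref{thm:C} needs no such margin and has no exceptional direction in $\Theta$.

Here is the mechanism. A hyperplane at which the density oscillates has many itineraries leading to other such hyperplanes, and such hyperplanes are sparse. Suppose that an itinerary left some freedom in the parameter. By changing parameter and itinerary alternately we could add up many nearly independent displacements, and their sum would not fit into a sparse set. So the itinerary essentially determines the parameter. This makes bad parameters so rare that a union over all directions is affordable.

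By passing to subsystems we obtain a statement without domination. A tuple is \emph{strongly irreducible} if it preserves no finite union of non-zero proper subspaces. It is \emph{proximal} if some $T_w$ has a simple eigenvalue of larger modulus than all its other eigenvalues.

\begin{theoremain}\label{thm:D}
Let $d\ge2$. Suppose that $T_1,\dots,T_m\in\mathrm{GL}(d,\R)$ are strongly irreducible and proximal, and satisfy \eqref{eq:half} and $s>1$. For almost every $a$, the orthogonal projection of $K_a$ onto every line contains an interval. The same holds for all affine systems sufficiently close to $(f_1,\dots,f_m)$.
\end{theoremain}

For the dimension of such projections see \cite{BHR,FX,BKK}. The stability comes from a covering condition in the original open form of \cite{NRR}, which we recover at the end. It is also a recurrent compact set in the sense of \cite{MY}.

Several other ingredients have precedents. Treating all ergodic measures with one null set of parameters follows B\'ar\'any, Simon and \'Spiewak \cite{BSS}; see also \cite{JR}. The limits in Section~\ref{sec:cover} are modelled on Furstenberg's \cite{Fu}. Density points in parameter space were used similarly in \cite{PSS}. Lemma~\ref{lem:chain} combines chains in the style of Katz and Tao \cite{KT} with local entropy averages \cite{HS} and Hochman's use of the central limit theorem \cite{Ho}. It is close in spirit to the projection theorems of Orponen \cite{Or} and Wu \cite{Wu}.

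\subsection*{Organization of the paper}
Section~\ref{sec:prelim} sets up admissible systems. Section~\ref{sec:cover} describes large families of bounded itineraries. Section~\ref{sec:rigid} proves a rigidity statement and deduces Theorem~\ref{thm:B}. Theorem~\ref{thm:C} is proved in Section~\ref{sec:entropy}, and Theorems~\ref{thm:A} and~\ref{thm:D} in Section~\ref{sec:proofs}. Section~\ref{sec:questions} lists what remains open.

\section{Preliminaries and Notation}\label{sec:prelim}

Throughout, $d\ge2$ and \eqref{eq:half} holds. By scaling we restrict to $a\in\cD:=\{\max_i|a_i|\le1\}$. Then $K_a$ lies in the ball of radius $2$, and each $f_i$ maps the closed ball $\B$ of radius $3$ into itself.

Logarithms are in base $2$. We write $[y]_j$ for the dyadic cube of side $2^{-j}$ containing $y$, $H$ for Shannon entropy, and $I$ for mutual information. The letters $C,c$ denote positive constants, and $\asymp$ means equality up to bounded factors.

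\subsection{Transversality}
To allow subsystems, our alphabet $\cA$ is a set of words of one fixed length $L_0$ in the symbols $1,\dots,m$. Unless stated otherwise, words are formed from letters of $\cA$. Put $f_w=f_{w_1}\circ\dots\circ f_{w_n}$ and $U_wa=f_w(0)$. For infinite $\omega$ put $U_\omega=\lim U_{\omega|n}$, where $\omega|n=\omega_1\cdots\omega_n$. These are linear maps $\R^{md}\to\R^d$, and $U_{uv}=U_u+T_uU_v$. Let
\[
\cN_0=\{b\in\R^{md}:U_\omega b\text{ does not depend on }\omega\in\cA^{\mathbb N}\}.
\]

\begin{lemma}\label{lem:trans}
(i) If two words, finite or infinite, have different first letters, then $|(U_\omega-U_{\omega'})^*\xi|\ge c|\xi|$ for all $\xi\in\R^d$.

(ii) If $\sum_{w\in\cA^n}\|T_w\|\not\to0$, then $\cN_0$ has codimension at least $2d$.
\end{lemma}

\begin{proof}
This is the argument of \cite{So}. Let $\omega^1,\dots,\omega^k$ begin with distinct symbols $i_1,\dots,i_k\in\{1,\dots,m\}$. On the coordinates $b_{i_1},\dots,b_{i_k}$, the map $b\mapsto(U_{\omega^j}b)_j$ differs from the identity by at most $\tau/(1-\tau)<1$ in the maximum norm. So it has a uniformly bounded right inverse. The case $k=2$ gives (i), after cancelling a common prefix of fewer than $L_0$ symbols. In (ii) we must have $\#\cA>2^{L_0}$. Hence three elements of $\cA$ consist of a common prefix followed by three distinct symbols, and the case $k=3$ applies.
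\end{proof}

\subsection{Admissible systems}
We represent a direction by either of its unit vectors $\theta$, and put
\[
r_w(\theta)=|T_w^*\theta|,\qquad\theta w=T_w^*\theta/r_w(\theta).
\]
Functions $p_i(\theta)$, $i\in\cA$, are extended to words by $p_{uv}(\theta)=p_u(\theta)p_v(\theta u)$.

\begin{definition}\label{def:adm}
An \emph{admissible system} consists of an alphabet $\cA$, a non-empty compact set $\Theta$ of directions with $\Theta i\subset\Theta$ for $i\in\cA$, and Lipschitz functions $p_i:\Theta\to(0,1)$ with sum $1$. We require that, for some $\varrho<1$ and all $\theta,\theta'\in\Theta$:
\begin{itemize}
\item[(A1)] $\angle(\theta w,\theta'w)\le C\varrho^{|w|}\angle(\theta,\theta')$;
\item[(A2)] $\kappa_w(\theta):=p_w(\theta)/r_w(\theta)\le C\varrho^{|w|}$;
\item[(A3)] the vectors $\theta w$ span $\R^d$.
\end{itemize}
\end{definition}

Weights are produced by a standard normalisation.

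\begin{lemma}\label{lem:norm}
Assume (A1). Let $g_i$ be positive Lipschitz functions on $\Theta$, and let $\Lambda$ be the exponential growth rate of $Z_n=\sum_{|w|=n}g_w$. There are positive Lipschitz $p_i$ with sum $1$ and $p_w\asymp\Lambda^{-|w|}g_w$.
\end{lemma}

\begin{proof}
By (A1) the functions $\log g_w$ are uniformly Lipschitz. Thus $Z_{n+k}\asymp Z_nZ_k$, and so $Z_n\asymp\Lambda^n$. A limit point $e$ of the Ces\`aro averages of $\Lambda^{-n}Z_n$ is positive and Lipschitz, and $\sum_ig_i(\theta)e(\theta i)=\Lambda e(\theta)$. Take $p_i(\theta)=g_i(\theta)e(\theta i)/(\Lambda e(\theta))$.
\end{proof}

Fix an admissible system until the end of Section~\ref{sec:entropy}. Since $\log r_w$ is uniformly Lipschitz and $\Theta$ spans, $r_w\asymp\|T_w\|$. By (A2), Lemma~\ref{lem:trans}(ii) applies. Let $P_\theta$ be the probability on $\cA^{\mathbb N}$ giving mass $p_w(\theta)$ to the cylinder $[w]$. It has full support and no atoms, and $dP_\theta/dP_{\theta'}=1+O(\angle(\theta,\theta'))$.

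Fix $\theta_0\in\Theta$. For $\omega\in\cA^{\mathbb Z}$, the \emph{past} $\omega^-=(\omega_j)_{j\le0}$ determines the direction $\theta(\omega)=\lim\theta_0\omega_{-n}\cdots\omega_0$. The \emph{future} $\omega^+=(\omega_j)_{j\ge1}$ determines $U_\omega:=U_{\omega^+}$. For a probability $\nu$ invariant under the shift $\sigma$, Jensen's inequality gives
\begin{equation}\label{eq:pressure}
h(\nu)+\int\log p_{\omega_1}(\theta(\omega))\,d\nu\le0 .
\end{equation}
Equality holds when the future has conditional law $P_{\theta(\omega)}$ given the past. A stationary version of the Markov chain $\theta\mapsto\theta i$ provides such a measure $\sm$. A H\"older potential on the full shift has a unique equilibrium state, which is ergodic \cite{Bo}. Hence $\sm$ is ergodic and is the only case of equality.

\subsection{Hyperplanes and projected measures}
Write $\ell=(\theta,x)$ for the hyperplane $\{z:\ip\theta z=x\}$. Normals lie in $\Theta$ unless stated otherwise. Put
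\[
\ell w:=f_w^{-1}\ell=\Big(\theta w,\ \frac{x-\ip\theta{U_wa}}{r_w(\theta)}\Big).
\]
Let $\cS_j(\theta)$ be the set of minimal words with $r_w(\theta)\le2^{-j}$. These satisfy $r_w(\theta)\asymp2^{-j}$ and $cj\le|w|\le j+1$.

Let $\mu_{a,\theta}$ be the law of $\ip\theta{U_\omega a}$ under $P_\theta$. Fix an even smooth probability density $\psi$ supported in $[-1,1]$. For real $j$ put $\psi_j(x)=2^j\psi(2^jx)$ and
\[
\Delta_j(a,\theta,\cdot)=(\psi_{j+1}-\psi_j)*\mu_{a,\theta}.
\]
For $j\ge0$, the function $\Delta_j(a,\ell)$ vanishes unless $\ell$ meets $\B$. If the cylinders of a finite set $\cS$ of words partition $\cA^{\mathbb N}$, then
\begin{equation}\label{eq:renorm}
\Delta_j(a,\ell)=\sum_{w\in\cS}\kappa_w(\theta)\,\Delta_{j+\log r_w(\theta)}(a,\ell w).
\end{equation}

\begin{lemma}\label{lem:L1}
There is $\beta\in(0,1)$ such that, for almost every $a$,
\[
C_a:=\sup_{j\ge0,\ \theta\in\Theta}2^{\beta j}\|\Delta_j(a,\theta,\cdot)\|_{L^1}<\infty .
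\]
\end{lemma}

\begin{proof}
Write $|\widehat\mu_{a,\theta}(\xi)|^2$ as an integral over pairs of sequences, and integrate in $a$ against a smooth cutoff. By Lemma~\ref{lem:trans}(i), a pair with longest common prefix $u$ contributes at most $C(1+|\xi|r_u(\theta))^{-2}$. For small $\eta>0$, (A2) gives
\[
\int_\cD|\widehat\mu_{a,\theta}(\xi)|^2da\le C|\xi|^{-1-4\eta}\sum_up_u(\theta)\kappa_u(\theta)r_u(\theta)^{-4\eta}\le C|\xi|^{-1-4\eta}.
\]
So the Sobolev norm $E(a,\theta)=\|\mu_{a,\theta}\|_{H^\eta}$ satisfies $\int_\cD E(a,\theta)\,da\le C$ for each $\theta$. By Borel--Cantelli, $\sum_{|w|\le j}p_w(\theta_0)E(a,\theta_0w)=O(j^3)$ for almost every $a$.

For $i\ge0$ we have $\|\Delta_i(a,\theta,\cdot)\|_1\le C2^{-\eta i}E(a,\theta)$, and the left side is $C2^i$-Lipschitz in $\theta$. Apply \eqref{eq:renorm} with $\cS=\cS_{(1-\eps)j}(\theta)$, and replace $\theta w$ by $\theta_0w$ using (A1). For large $j$ this gives
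\[
\|\Delta_j(a,\theta,\cdot)\|_1\le C2^{\eps j}\varrho^{cj}+C2^{-\eta\eps j}\sum_{|w|\le j}p_w(\theta_0)E(a,\theta_0w).
\]
A small fixed $\eps$ proves the lemma.
\end{proof}

If $C_a<\infty$, every $\mu_{a,\theta}$ has a density $\phi(a,\theta,\cdot)=\psi_0*\mu_{a,\theta}+\sum_{n\ge0}\Delta_n$. On each set $\{C_a\le C\}$, the map $(a,\theta)\mapsto\phi(a,\theta,\cdot)\in L^1$ is continuous.

\section{From Covering to Multiple Covering}\label{sec:cover}

The \emph{bounded itineraries} of length $n$ of $\ell=(\theta,x)$ are the elements of
\[
W_n(a,\ell)=\{w\in\cA^n:\ell w\text{ meets }\B\}=\{w\in\cA^n:|x-\ip\theta{U_wa}|\le3r_w(\theta)\}.
\]
Prefixes of bounded itineraries are bounded itineraries. The \emph{weight} of $\cW\subset W_n(a,\ell)$ is $\kappa(\cW)=\sum_{w\in\cW}\kappa_w(\theta)$. A \emph{random element} of $\cW$ is always drawn with probability $\kappa_w(\theta)/\kappa(\cW)$. Covering on average is the identity
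\begin{equation}\label{eq:average}
\frac16\int_{-3}^3\kappa\big(W_n(a,\theta,x)\big)\,dx=1 .
\end{equation}

\begin{definition}[Multiple covering]\label{def:mc}
Let $V\subset\R^{md}$ be a subspace, and let $w$ be a random element of $\cW\subset W_n(a,\ell)$. A prefix $u$ is \emph{$(V,c)$-branching} if
\[
\Var\big(\ip\theta{U_wb}\mid w\text{ begins with }u\big)\ge c\,r_u(\theta)^2|b|^2\qquad\text{for all }b\in V.
\]
The \emph{multiple covering condition} holds at $a$ if there is a coordinate subspace $V$ of dimension $d+1$ with the following property. For every $\eps>0$ there are $c,\gamma,n_0>0$ such that, for all $n\ge n_0$, all $\ell$, and all $\cW\subset W_n(a,\ell)$ with $\kappa(\cW)\ge2^{-\gamma n}$, the expected number of prefixes of $w$ that are not $(V,c)$-branching is at most $\eps n$.
\end{definition}

After a branching prefix there are at least $d+2$ layers, and they depend on $a$ in an affinely independent way.

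In this section we show that all large families have the same statistics. For $\omega\in\cA^{\mathbb Z}$ let $\ell(\omega)$ be the hyperplane through $U_\omega a$ with normal $\theta(\omega)$. Then $\ell(\sigma\omega)=\ell(\omega)\omega_1$. Let $\cG$ be the $\sigma$-algebra generated by $\omega^-$ and $\ell(\omega)$. For an invariant probability $\nu$ put
\[
h_a(\nu)=H_\nu(\omega_1\mid\cG),\qquad\chi(\nu)=-\int\log r_{\omega_1}(\theta(\omega))\,d\nu .
\]
The $\sigma$-algebra $\sigma^{-1}\cG$ is generated by $\cG$ and $\omega_1$. So the conditional information of $\omega|n$ given $\cG$ is a Birkhoff sum, with mean $nh_a(\nu)$. The past determines the ergodic component, so $h_a(\nu)$ is the average of $h_a$ over the ergodic components.

\begin{lemma}\label{lem:fibre}
For almost every $a$, every ergodic $\nu$ satisfies $h_a(\nu)\le\max\{0,h(\nu)-\chi(\nu)\}$.
\end{lemma}

\begin{proof}
Let $q$ be a convex combination, with positive coefficients, of all Markov measures of finite order with uniform initial law and positive rational transition probabilities. By the ergodic theorem, $\limsup-\frac1n\log q[\omega|n]\le h(\nu)$ almost surely, for every ergodic $\nu$.

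Choose an integer $k$ with $\varrho^k\le\min r_i$. Consider words $v=v^-v^+$ and $w$ with $|v^-|=kn$, $|v^+|=|w|=n$ and $v_1^+\ne w_1$. Put $\rho(v,w)=\|T_{v^+}\|+\|T_w\|$. Call the pair \emph{close} if
\[
|\ip{\theta_0v^-}{(U_{v^+}-U_w)a}|\le C_0\,\rho(v,w).
\]
Fix $C_0$ so large that $v=\omega_{1-kn}\cdots\omega_n$ and $w=\omega'|n$ are close whenever $\omega,\omega'$ have the same past, $\ell(\omega)=\ell(\omega')$ and $\omega_1\ne\omega_1'$. By Lemma~\ref{lem:trans}(i), the function
\[
Z_n(a)=\sum_{(v,w)\text{ close}}q[v]\,q[w]\,\rho(v,w)^{-1}
\]
has integral at most $C$. So for almost every $a$ we have $Z_n(a)\le n^2$ for large $n$. Fix such an $a$.

Let $\nu$ be ergodic with $h_a=h_a(\nu)>0$, and write $h=h(\nu)$, $\chi=\chi(\nu)$. Draw $\omega,\omega'$ from $\nu$, conditionally independently given $\cG$, and define $v,w$ as above. Then $\omega_1\ne\omega_1'$ with positive probability. Fix $\eps>0$. By the theorems of Birkhoff and Shannon--McMillan, for large $n$ there is an event of probability at least $c$ on which $\omega_1\ne\omega'_1$ and
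\begin{gather*}
\nu[v]\le2^{-(h-\eps)|v|},\qquad\nu([w]\mid\cG)\le2^{-(h_a-\eps)n},\\
q[v]q[w]\ge2^{-(h+\eps)(|v|+n)},\qquad\rho(v,w)\le2^{-(\chi-\eps)n}.
\end{gather*}
By the first line, at least $c\,2^{(h-\eps)|v|+(h_a-\eps)n}$ different pairs occur on this event, and all are close. The second line then gives $n^2\ge c\,2^{(h_a-h+\chi-(2k+5)\eps)n}$. Let $n\to\infty$ and then $\eps\to0$.
\end{proof}

Let $\nu_\omega$ be the conditional law of the future given $\cG$ under $\sm$. When needed, we extend finite words by repeating a fixed letter.

\begin{proposition}\label{prop:stat}
For almost every $a$ we have $h_a(\sm)>0$, and the following holds. Let $n_k\to\infty$ and $\cW_k\subset W_{n_k}(a,\ell_k)$, with $\liminf\frac1{n_k}\log\kappa(\cW_k)\ge0$. Then $\frac1{n_k}\log\kappa(\cW_k)\to0$.

Moreover, let $w$ be a random element of $\cW_k$, let $j$ be independent and uniform in $\{0,\dots,n_k-1\}$, and let $\lambda$ be the law of $\sigma^jw$ given $j$ and $w|j$. Then $(\ell_k(w|j),\lambda)$ converges in law to $(\ell(\omega),\nu_\omega)$, where $\omega$ has law $\sm$.
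\end{proposition}

\begin{proof}
Take $a$ as in Lemma~\ref{lem:fibre}, and extend $w$ in both directions. Pass to any subsequence along which $\frac1{n_k}\log\kappa(\cW_k)\to s_0\ge0$ and $(\sigma^jw,\lambda)$ converges in law. Denote the limit by $(\omega,\lambda)$. The law $\nu$ of $\omega$ is invariant, and $\lambda$ is the conditional law of $\omega^+$ given $(\omega^-,\lambda)$.

The hyperplanes $\ell(\sigma^jw)$ and $\ell_k(w|j)$ are within $C(\varrho^j+\tau^{n_k-j})$ of each other. Hence, in the limit, $\eta\mapsto\ip{\theta(\omega)}{U_\eta a}$ has zero variance under $\lambda$. So $(\omega^-,\lambda)$ determines $\ell(\omega)$.

Write $F(\nu)=\int\log\kappa_{\omega_1}(\theta(\omega))\,d\nu$, which is negative by (A2). We have $H(w)=\log\kappa(\cW_k)-\E\log\kappa_w$, so $H(w)/n_k\to s_0-F(\nu)$. By the chain rule, the mean entropy of the first $L$ letters under $\lambda$ is $LH(w)/n_k+o(1)$. In the limit,
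\begin{equation}\label{eq:limitentropy}
L(s_0-F(\nu))=H(\omega|L\mid\omega^-,\lambda)\le H_\nu(\omega|L\mid\cG)=Lh_a(\nu).
\end{equation}
For each ergodic component $\nu'$, Lemma~\ref{lem:fibre} and \eqref{eq:pressure} give
\[
h_a(\nu')+F(\nu')\le\max\Big\{F(\nu'),\ h(\nu')+\int\log p_{\omega_1}(\theta(\omega))\,d\nu'\Big\}\le0,
\]
and the value $0$ is possible only for $\nu'=\sm$. Therefore $s_0=0$ and $\nu=\sm$. Also \eqref{eq:limitentropy} is an equality for every $L$, which forces $\lambda=\nu_\omega$.

Finally, sequences $\cW_k$ as in the statement exist by \eqref{eq:average}. Hence $h_a(\sm)=-F(\sm)>0$.
\end{proof}

\begin{corollary}\label{cor:frostman}
For almost every $a$, $\sup_\ell\kappa(W_n(a,\ell))\le2^{o(n)}$. Moreover $\mu_{a,\theta}(J)\le2^{-j+o(j)}$, uniformly over $\theta\in\Theta$ and intervals $J$ of length $2^{-j}$.
\end{corollary}

\begin{proof}
The first bound is contained in Proposition~\ref{prop:stat}. Every $w\in\cS_j(\theta)$ whose projected cylinder meets $J$ is a bounded itinerary of one of $O(1)$ hyperplanes. It has length at most $j+1$, and $p_w\le2^{-j}\kappa_w$. Summing gives the second bound.
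\end{proof}

\section{Rigidity}\label{sec:rigid}

We now show that only trivial deformations of $a$ can move all the layers over a hyperplane together. Consider the quadratic form
\[
Q_\omega(b)=\Var_{\eta\sim\nu_\omega}\ip{\theta(\omega)}{U_\eta b},\qquad b\in\R^{md}.
\]

\begin{proposition}\label{prop:rigid}
For almost every $a$, the kernel of $Q_\omega$ is $\sm$-almost surely a fixed subspace $\cN(a)\subset\R a+\cN_0$.
\end{proposition}

\begin{proof}
Conditioning $\nu_\omega$ on the letter $\omega_1$ and shifting gives $\nu_{\sigma\omega}$. Hence $\ker Q_\omega\subset\ker Q_{\sigma\omega}$. The two dimensions have the same law, so the kernels agree. By ergodicity they are almost surely a fixed subspace $\cN(a)$.

\smallskip\noindent\emph{Step 1: continuity.}
Work on a set $\{C_a\le C\}$. Let $G_b(a,\theta,x)$ be the conditional expectation under $P_\theta$ of $\ip\theta{U_\eta b}$, given $\ip\theta{U_\eta a}=x$. It is bounded by $C|b|$. The function $\Gamma_b=G_b\phi$ is the $L^1$ limit of
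\[
\sum_{|w|=n}\ip\theta{U_wb}\,\kappa_w(\theta)\,\phi(a,\ell w),
\]
uniformly in $a,\theta$ and bounded $b$. So $\Gamma_b(a,\theta,\cdot)\in L^1$ is continuous in $(a,\theta,b)$. Hence so is the mean conditional variance
\[
\mathcal Q(a,\theta,b)=\int\ip\theta{U_\eta b}^2dP_\theta(\eta)-\int_{\phi>0}\Gamma_b^2/\phi .
\]
Let $\Theta_0$ be the support of $\theta(\omega)$ under $\sm$. It is closed, and $\Theta_0i\subset\Theta_0$. Then $b\in\cN(a)$ if and only if $\mathcal Q(a,\theta,b)=0$ for all $\theta\in\Theta_0$. In particular $\cN$ is a Borel map.

By Lusin's theorem it suffices to treat a density point $a_0$ of a compact set $A_1$ on which $C_a$ is bounded and $\cN$ is continuous. We may assume $h_{a_0}(\sm)>0$. Fix $b_0\in\cN(a_0)$.

\smallskip\noindent\emph{Step 2: a functional equation.}
Since $h_{a_0}(\sm)>0$, there are $\theta\in\Theta_0$ and sequences $\eta,\eta'$ with $\eta_1\ne\eta_1'$ and $\ip\theta{U_\eta a_0}=\ip\theta{U_{\eta'}a_0}$. Let $u,u'\in\cS_j(\theta)$ be their prefixes, and put
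\[
B_j=\frac{r_{u'}(\theta)}{r_u(\theta)},\qquad t_j(a)=\frac{\ip\theta{(U_{u'}-U_u)a}}{r_u(\theta)} .
\]
Along a subsequence, $B_j\to B>0$, $\theta u\to\theta_1$ and $\theta u'\to\theta_2$.

Let $a\in A_1$ and $b\in\cN(a)$. The conditional variance vanishes, so $G_b(a,\ell)=\ip\theta{U_ub}+r_u(\theta)G_b(a,\ell u)$ for almost every $x$ with $\phi(a,\ell u)>0$. The same holds for $u'$. Hence
\begin{equation}\label{eq:const}
G_b(a,\theta u,B_jy+t_j(a))-B_jG_b(a,\theta u',y)
\end{equation}
is almost everywhere constant on the set of $y$ where both corresponding densities are positive.

We have $t_j(a_0)=O(1)$, and $|\nabla t_j|\asymp2^j$ by Lemma~\ref{lem:trans}(i). As $a_0$ is a density point, for every $t\in\R$ there are $a_j\in A_1$ with $a_j\to a_0$ and $t_j(a_j)\to t$. Choose $b_j\in\cN(a_j)$ with $b_j\to b_0$. By Step 1 we may pass to the limit in \eqref{eq:const} along an almost everywhere convergent subsequence. Put $G_i=G_{b_0}(a_0,\theta_i,\cdot)$ and $E_i=\{\phi(a_0,\theta_i,\cdot)>0\}$. We obtain, for every $t$,
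\[
G_1(By+t)-BG_2(y)\ \text{ is constant for almost all }y\in E_2\text{ with }By+t\in E_1 .
\]

\smallskip\noindent\emph{Step 3: solving the equation.}
Fix $h$. By Fubini's theorem,
\[
G_1(z+h)-G_1(z)=B\big(G_2(y+h/B)-G_2(y)\big)
\]
for almost all $(y,z)$ with $z,z+h\in E_1$ and $y,y+h/B\in E_2$. Finitely many small translates of a set of positive measure intersect in positive measure. So for small $h$ the left side is almost everywhere a constant on $E_1\cap(E_1-h)$, and this constant is additive in small $h$. It is bounded, so it equals $\lambda h$ for some $\lambda\in\R$. By Fubini's theorem again, $G_1(z)-\lambda z$ is constant on a subset of $E_1$ of positive measure.

Put $b'=b_0-\lambda a_0$. Since $\mathcal Q(a_0,\theta_1,b_0)=0$, the variable $\ip{\theta_1}{U_\eta b'}$ has an atom under $P_{\theta_1}$. By martingale convergence there are cylinders $[v]$ in which this atom has conditional probability tending to $1$. For a limit point $\theta_*$ of $\theta_1v$, the function $\ip{\theta_*}{U_\eta b'}$ has zero variance under $P_{\theta_*}$, so it is constant. Then $\ip{\theta_*w}{U_\eta b'}$ is constant for every $w$, and (A3) gives $b'\in\cN_0$.
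\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:trans}(ii), $\cN(a)$ has codimension at least $2d-1\ge d+1$. Choose a coordinate subspace $V$ of dimension $d+1$ with $V\cap\cN(a)=0$. Given $\eps$, choose $c$ such that $Q_\omega>2c$ on the unit sphere of $V$ with probability greater than $1-\eps/2$. This is an open condition on $(\ell(\omega),\nu_\omega)$. If no $\gamma,n_0$ worked, the counterexamples with $\gamma=1/k$ and $n_0=k$ would contradict Proposition~\ref{prop:stat}.
\end{proof}

\section{The Entropy of Bounded Itineraries}\label{sec:entropy}

Call a Borel set $A\subset\cD$ \emph{uniform} if $C_a$ is bounded on $A$, and Corollary~\ref{cor:frostman} and Definition~\ref{def:mc} hold on $A$ with common rates, common constants and a common $V$. By Egorov's theorem, countably many uniform sets cover almost all of $\cD$. Put $D=\dim V=d+1$.

For $a$ in a uniform set and $j\ge0$, Corollary~\ref{cor:frostman} has two immediate consequences.
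\begin{itemize}
\item[(F1)] Consider words with disjoint cylinders and $r_w(\theta)\asymp2^{-j}$, whose points $\ip\theta{U_wa}$ lie in one interval of length $O(2^{-j})$. Their total weight is at most $2^{o(j)}$.
\item[(F2)] $|\Delta_j|\le2^{o(j)}$. Moving $(a,\theta,x)$ by $\delta\le2^{-j}$ changes $\Delta_j$ by at most $2^{j+o(j)}\delta$.
\end{itemize}

Theorem~\ref{thm:C} will follow from the next estimate.

\begin{proposition}\label{prop:except}
Let $A$ be uniform. There is $\eta>0$ such that for all large integers $n$, every $\theta\in\Theta$ and every translate $V'$ of $V$, the set
\[
\{a\in A\cap V':\ \sup_x|\Delta_n(a,\theta,x)|\ge2^{-\eta n}\}
\]
meets at most $2^{3n/2}$ dyadic cubes of side $2^{-n}$.
\end{proposition}

We first isolate the probabilistic core. In the application, $t$ is a rescaled parameter, $X$ is the position of a hyperplane, and $Y$ is its position after the itinerary $w$.

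\begin{lemma}\label{lem:chain}
Given $D\ge1$ and $\beta'\in(0,1)$, there is $\eps_1>0$ such that for all $R,c>0$ there is $\eps_2>0$ with the following property. Let $M$ be large and $M'=\lfloor M/(16D)\rfloor$. Let $t\in[0,1)^D$, $X\in[0,1)$ and $w$ be finitely valued random variables. Let $v=v(w)\in\R^D$ with $|v|\le R$, and put $Y=X-v\cdot t$. Let $w_{(0)},w_{(1)},\dots$ be functions of $w$, each determining the previous one, with $w_{(j)}=w$ for $j\ge M$. Assume:
\begin{itemize}
\item[(a)] $w_{(j)}$ determines $v$ up to an error $R2^{-j}$. The expected number of $j\le M$ for which $\Cov(v\mid w_{(j)})\ge c4^{-j}\mathrm{Id}$ fails is at most $\eps_1M$.
\item[(b)] Given $[t]_M$ and $[X]_{M-M'}$, there are at most $2^{(1-\beta')M'}$ possible values of $[X]_M$.
\item[(c)] $H([t]_M)\ge M/4$.
\end{itemize}
Then $I(w;t,X)+I([t]_M;w,[Y]_M)\ge\eps_2M$.
\end{lemma}

\begin{proof}
Suppose not, with $\eps_2\le1/32$. Let $k=4^L$, with $L$ to be chosen.

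\smallskip\noindent\emph{Step 1: a chain.}
Form the Markov chain
\[
(t_0,X_0)\to(w_1,[Y_1]_M)\to(t_1,X_1)\to\dots\to(w_k,[Y_k]_M)\to(t_k,X_k)
\]
in which any two neighbours have the joint law of $(t,X)$ and $(w,[Y]_M)$. Let $\bar t_i$ be the lower corner of $[t_i]_M$, and put $\delta_i=\bar t_i-\bar t_{i-1}$. We measure $\delta_i$ in the maximum norm, so $|\delta_i|\le1$. Then
\begin{equation}\label{eq:sum}
X_k=X_0+S+O(k2^{-M}),\qquad S:=\sum_{i=1}^kv(w_i)\cdot\delta_i .
\end{equation}
Let $\cF$ be generated by $t_0,X_0,\bar t_1,\dots,\bar t_k$. By (b) and \eqref{eq:sum}, on every atom of $\cF$,
\begin{equation}\label{eq:upper}
H([S]_M\mid[S]_{M-M'})\le(1-\beta')M'+O_k(1).
\end{equation}
The Markov property gives
\[
H(w_1,\bar t_1,\dots,w_k,\bar t_k\mid t_0,X_0)\ge k\big(H(w)+H([t]_M)-\eps_2M\big).
\]
This has two consequences. First, let $\Pi$ be the law of $k$ independent copies of $w$. The relative entropy of the law of $(w_1,\dots,w_k)$ given $\cF$, with respect to $\Pi$, has mean
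\begin{equation}\label{eq:KL}
kH(w)-H(w_1,\dots,w_k\mid\cF)\le k\eps_2M .
\end{equation}
Second, $\sum_iH(\delta_i)\ge k(1/4-\eps_2)M$. Call step $i$ \emph{long} if $|\delta_i|\ge2^{M'-M}$. We have $H(\delta_i)\le DM'+DM\Pr(i\text{ is long})+O(1)$. So the expected proportion of long steps is at least $1/(8D)$. Let $\cE\in\cF$ be the event that at least $k/(16D)$ steps are long. Then $\Pr(\cE)\ge1/(16D)$.

\smallskip\noindent\emph{Step 2: most scales are regular.}
Put $j_i=\max\{0,j+\lceil\log|\delta_i|\rceil\}$, with $j_i=0$ if $\delta_i=0$. Let $\cF_j$ be generated by $\cF$ and the variables $(w_i)_{(j_i)}$. On an atom of $\cF_j$, each summand of $S$ ranges in an interval of length $C2^{-j}$, where $C=C(R,D)$. Choose $L'$ with $Ck2^{-L'}\le1$. Then $\cF_{j+L'}$ determines $S$ up to $2^{-j}$.

For $M-M'<j\le M$, call an atom of $\cF_j$ inside $\cE$ \emph{regular} if:
\begin{itemize}
\item[(1)] for at least $k/(32D)$ long steps $i$, the covariance bound in (a) holds at the value $(w_i)_{(j_i)}$;
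\item[(2)] the true law and $\Pi$, both conditioned on the atom and restricted to $\cF_{j+L'}$, are within $k^{-2}$ in total variation.
\end{itemize}
For a long step, $j\mapsto j_i$ is injective on this range, with values at most $M$. By (a) and Markov's inequality, the probabilities that (1) fails inside $\cE$ sum over $j$ to at most $32D\eps_1M$.

By the chain rule and \eqref{eq:KL}, the mean relative entropies of the laws in (2) sum to at most $L'k\eps_2M$. By the inequalities of Pinsker and Markov, the probabilities that (2) fails sum to at most $L'k^5\eps_2M$.

Choose $\eps_1$ in terms of $D,\beta'$, and $\eps_2$ in terms of $D,\beta',k,L'$, so that each of these bounds is at most $\beta'M'/(64D)$. Then
\begin{equation}\label{eq:regular}
\sum_j\Pr(\text{the atom of }\cF_j\text{ is regular})\ge(1-\beta'/2)M'\Pr(\cE).
\end{equation}

\smallskip\noindent\emph{Step 3: regular scales have almost full entropy.}
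Condition on a regular atom. Under $\Pi$ the summands of $2^jS$ are independent and range in intervals of bounded length. At least $k/(32D)$ of them have variance at least $c/4$. So $2^jS$ has variance at most $C_1k$. By the Berry--Esseen theorem, it lies in any given interval of length $5$ with probability at most $C_1k^{-1/2}$. Here $C_1$ depends only on $c,R,D$.

By (2), and since $2^jS$ has range $O(k)$, the same bounds hold under the true law for intervals of length $1$, with a larger $C_1$. Thus $H([S]_j)\ge L-O(1)$. Also $2^{j-L}S$ has bounded variance, so $H([S]_{j-L})=O(1)$. On a regular atom we therefore have
\[
H([S]_j\mid[S]_{j-L})\ge L-C_2,\qquad C_2=C_2(c,R,D).
\]
Fix $L\ge4C_2/\beta'$. On each atom of $\cF$,
\[
\sum_{M-M'<j\le M}H([S]_j\mid[S]_{j-L})\le L\,H([S]_M\mid[S]_{M-M'})+L^2 .
\]
Further conditioning on $\cF_j$ only decreases the terms on the left. Integrate over $\cE$ and use \eqref{eq:upper} and \eqref{eq:regular}. We get $(1-\beta'/4)(1-\beta'/2)\le1-\beta'+O_k(1/M')$, which is false for large $M$.
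\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:except}]
Suppose the proposition fails. Then along a sequence $n\to\infty$ there are $\theta$, $V'$, a finitely valued random $a\in A\cap V'$ and a function $x=x(a)$ with
\[
H([a]_n)\ge3n/2,\qquad|\Delta_n(a,\ell)|\ge2^{-o(n)},\qquad\ell=(\theta,x).
\]
Fix a large integer $N\ge7D$, and put $M=\lfloor n/N\rfloor$. All errors $o(n)$ and $O(1)$ below are uniform for fixed $N$.

\smallskip\noindent\emph{Step 1: a random itinerary.}
We construct words $u_i\in\cS_{iM}(\theta)$ for $0\le i<N$, each extending the previous one, such that
\begin{equation}\label{eq:bad}
|\Delta_{n+\log r_{u_i}(\theta)}(a,\ell u_i)|\ge\zeta_i,\qquad\zeta_i=2^{-o(n)} .
\end{equation}
Start with the empty word. Given $a$ and $u_i$, expand the left side of \eqref{eq:bad} by \eqref{eq:renorm}, over the words $w$ with $u_iw\in\cS_{(i+1)M}(\theta)$. By (F1) and (F2), some $\Omega=2^{o(n)}$ bounds both the total weight of the non-zero terms and every value of $|\Delta|$ that occurs.

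Put $\zeta_{i+1}=\zeta_i/(2\Omega)$. The words $w$ for which $u_iw$ satisfies \eqref{eq:bad} with $\zeta_{i+1}$ then have weight at least $\zeta_{i+1}$. Keep those of one common length, losing a factor $O(n)$. They are bounded itineraries of $\ell u_i$. Let $w$ be a random element of this family, and put $u_{i+1}=u_iw$. Thus
\begin{equation}\label{eq:dominated}
\Pr(w\mid a,u_i)\le2^{o(n)}\kappa_w(\theta u_i).
\end{equation}

Put $y_i=x-\ip\theta{U_{u_i}a}$, so that $|y_i|\le3\cdot2^{-iM}$. Define
\[
\sa_i=[a]_{n-iM},\qquad\sy_i=[y_i]_n,\qquad\sy_i'=[y_i]_{n-M},\qquad\sC_i=(u_i,\sa_{i+1},\sy_i').
\]
From now on $0\le i\le N-2$.

\smallskip\noindent\emph{Step 2: little information is exchanged.}
The value of $\sC_i$ determines $\theta u_i$. It also determines $a$ and $\ell u_i$ up to $O(2^{-M})$. By (F1), the words $w$ compatible with it have total weight at most $2^{o(n)}$. Comparing \eqref{eq:dominated} with the normalised weights gives
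\begin{equation}\label{eq:indep}
I(u_{i+1};a\mid\sC_i)=o(n).
\end{equation}

Let $F_i=H(\sy_i\mid u_i,\sa_i,\sy_i')$, which lies in $[0,M]$, and define $F_{N-1}$ likewise. Given $u_{i+1}$, the difference $y_i-y_{i+1}$ is a linear function of $a$ of norm $O(2^{-iM})$. So $\sy_i$ and $\sy_{i+1}$ determine each other up to $O(1)$ choices given $(u_{i+1},\sa_i)$. The same holds for $\sy_i'$ and $\sy'_{i+1}$ given $(u_{i+1},\sa_{i+1})$. Together with \eqref{eq:indep}, this yields
\begin{align*}
H(\sy_{i+1}\mid u_{i+1},\sC_i)&=F_{i+1}+O(1),\\
H(\sy_{i+1}\mid u_{i+1},\sC_i,\sa_i)&=H(\sy_i\mid u_{i+1},\sC_i,\sa_i)+O(1)=F_i+o(n).
\end{align*}
Subtracting, and using \eqref{eq:indep} again, we find
\[
e_i:=I(u_{i+1};a\mid\sC_i)+I(\sa_i;u_{i+1},\sy_{i+1}\mid\sC_i)=F_{i+1}-F_i+o(n).
\]
The sum telescopes, so for large $n$,
\begin{equation}\label{eq:telescope}
\sum_ie_i\le2M .
\end{equation}

\smallskip\noindent\emph{Step 3: the parameter retains entropy.}
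Let $u=u_{N-1}$. By \eqref{eq:dominated}, $\Pr(u\mid a)\le2^{n+o(n)}p_u(\theta)$. Hence $I(a;u)\le n+o(n)$, and $H(\sa_0\mid u)\ge n/2-o(n)$. Since
\[
y_i=y_{N-1}+\ip\theta{(U_u-U_{u_i})a},
\]
the pair $(u,\sa_{i+1})$ determines $\sC_i$ up to $O(1)$ choices. Also $H(\sa_{N-1})\le DM+O(1)$. The chain rule gives
\[
\sum_iH(\sa_i\mid\sC_i)\ge n/2-DM-o(n)\ge NM/3 .
\]
Subtract $N/24$ times \eqref{eq:telescope}. We obtain an index $i$ and a value of $\sC_i$ such that, conditionally on this value, $H(\sa_i)-Ne_i/24\ge M/4$. Here $e_i$ also denotes the corresponding conditional quantity. We keep this conditioning for the rest of the proof. As $H(\sa_i)\le DM$,
\begin{equation}\label{eq:cell}
H(\sa_i)\ge M/4,\qquad e_i\le24DM/N .
\end{equation}

\smallskip\noindent\emph{Step 4: applying Lemma~\ref{lem:chain}.}
Let $a_*,y_*$ be the lower corners of $\sa_{i+1},\sy_i'$, and write $u_{i+1}=u_iw$. Identify $V$ with $\R^D$, and put
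\[
t=2^{n-(i+1)M}(a-a_*),\qquad X=2^{n-M}(y_i-y_*),\qquad v\cdot b=2^{iM}\ip\theta{T_{u_i}U_wb}\quad(b\in V).
\]
Then $Y=X-v\cdot t$ differs from $2^{n-M}y_{i+1}$ by a function of $w$. So the sum of mutual informations in Lemma~\ref{lem:chain} is $e_i+O(1)$. Hypothesis (c) holds by \eqref{eq:cell}. Take $\beta'=\beta/2$, and let $\eps_1$ be given by the lemma.

To check (a), for $j\le M$ let $w_{(j)}$ be the prefix of $w$ with $u_iw_{(j)}\in\cS_{iM+j}(\theta)$. It determines $v$ up to $R2^{-j}$, for a constant $R$. Each prefix equals $w_{(j)}$ for boundedly many $j\le M$.

Given $a$, the word $w$ is a random element of a family of weight at least $2^{-o(n)}$ and length between $cM$ and $M+1$. Apply the multiple covering condition with $\eps$ a small multiple of $\eps_1$. For some $c>0$, the bound $\Cov(v\mid a,w_{(j)})\ge2c4^{-j}\mathrm{Id}$ fails for at most $\eps_1M/2$ values of $j$ on average. Now
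\[
\Cov(v\mid w_{(j)})\ge\E\big[\Cov(v\mid a,w_{(j)})\mid w_{(j)}\big],
\]
so (a) follows from Markov's inequality. The constants $R,c$ do not depend on $N$.

To check (b), fix $\sa_i$ and $[y_i]_{n-M'}$. Put $\theta'=\theta u_i$ and $j=n+\log r_{u_i}(\theta)=n-iM+O(1)$. Then $x'=y_i/r_{u_i}(\theta)$ lies, with a margin $2^{-j}$, in a fixed interval $J$ of length $O(2^{M'-j})$. By \eqref{eq:renorm} with $\cS=\cS_{j-M'}(\theta')$, (F1) and Lemma~\ref{lem:L1}, every $a'\in A$ satisfies
\begin{equation}\label{eq:local}
\int_J|\Delta_j(a',\theta',z)|\,dz\le2^{M'-j-\beta M'+o(n)} .
\end{equation}
Divide the cube $\sa_i$ into $2^{o(n)}$ sufficiently small cubes, and choose a point $a'\in A$ in each one that meets $A$. By \eqref{eq:bad} and (F2), for every possible pair $(a,x')$ the corresponding $a'$ has $|\Delta_j(a',\theta',\cdot)|\ge\zeta_i/2$ on an interval of length $2^{-j-o(n)}$ about $x'$. By \eqref{eq:local}, the possible $x'$ occupy at most $2^{(1-\beta)M'+o(n)}$ intervals of length $2^{-j}$. This gives (b).

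The lemma now gives $24DM/N+O(1)\ge\eps_2M$, with $\eps_2$ independent of $N$. For $N>25D/\eps_2$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $A$ be uniform, and take $\eta<1/(8d)$ as in Proposition~\ref{prop:except}. Choose a $2^{-(1+2\eta)n}$-net of $\Theta$ with $O(2^{(d-1)(1+2\eta)n})$ points. Suppose that $a\in A$, $n$ is large and $\sup_\ell|\Delta_n(a,\ell)|>2^{1-\eta n}$. By (F2), $a$ belongs to the set in Proposition~\ref{prop:except} for some $\theta$ in the net. By Fubini's theorem, these $a$ have measure at most
\[
C\,2^{(d-1)(1+2\eta)n}\,2^{3n/2}\,2^{-(d+1)n}\le C2^{-n/4}.
\]
So for almost every $a\in A$ we have $\sup_\ell|\Delta_n(a,\ell)|=O(2^{-\eta n})$. Each $\Delta_n$ is $C4^n$-Lipschitz in $(\theta,x)$. Hence the series defining $\phi$ converges to a H\"older function.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:D}}\label{sec:proofs}

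\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $\cA=\{1,\dots,m\}$, and let $\Theta$ be as in the definition of domination. We have $r_w(\theta)\asymp\alpha_1(T_w)$ on $\Theta$. Otherwise some $\theta\in\Theta$ would be very close to the most contracted direction of a very eccentric $T_w^*$. The image of a fixed small neighbourhood of $\Theta$ would then fill almost all of the projective line, although it lies in $\Theta$.

The identity
\[
\sin\angle(\theta w,\theta'w)=\frac{|\det T_w|}{r_w(\theta)r_w(\theta')}\sin\angle(\theta,\theta')
\]
now gives (A1), and irreducibility gives (A3). Apply Lemma~\ref{lem:norm} to $g_i=|\det T_i|^{s-1}r_i^{2-s}$, for which $\Lambda=1$. We obtain
\begin{equation}\label{eq:weights}
p_w\asymp\alpha_1(T_w)\alpha_2(T_w)^{s-1},\qquad\kappa_w\asymp\alpha_2(T_w)^{s-1}.
\end{equation}
Since $s>1$, (A2) holds and the system is admissible.

Take $a$ as in Theorem~\ref{thm:C} and Corollary~\ref{cor:frostman}. The densities are uniformly bounded, so for all $\theta\in\Theta$, words $u$ and intervals $J$,
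\begin{equation}\label{eq:strip}
P_\theta\{\omega\in[u]:\ip\theta{U_\omega a}\in J\}\le C\kappa_u(\theta)|J| .
\end{equation}

\emph{Slices.} Let $\ell=(\theta,x)$. Consider the words $w\in\cS_j(\theta)$ with $f_w(K_a)\cap\ell\ne\emptyset$. By \eqref{eq:strip} for the empty word, their total weight is at most $C$. Each segment $\ell\cap f_w(\B)$ has length at most $6|\det T_w|/r_w(\theta)\le C\alpha_2(T_w)$. Letting $j\to\infty$ and using \eqref{eq:weights}, we get $\cH^{s-1}(K_a\cap\ell)\le C$.

\emph{Hausdorff measure.} The ellipse $f_w(\B)$ is covered by $C\alpha_1(T_w)/\alpha_2(T_w)$ discs of radius $\alpha_2(T_w)$. By \eqref{eq:weights}, $\cH^s(K_a)<\infty$.

Now assume strong separation. Fix $\theta\in\Theta$, and let $\mu$ be the law of $U_\omega a$ under $P_\theta$. It has no atoms. Let $B$ be a disc of radius $R$ containing at least two points of $K_a$. Let $u$ be the longest word with $B\cap K_a\subset f_u(K_a)$. Then $B$ meets two of the sets $f_{ui}(K_a)$, so $\alpha_2(T_u)\le CR$. By \eqref{eq:strip} and \eqref{eq:weights},
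\[
\mu(B)\le C\kappa_uR\le CR^s .
\]
The mass distribution principle gives $\cH^s(K_a)>0$.

\emph{Assouad dimension.} Since $\dim_A\ge\dim_H$, it suffices to cover $B\cap K_a$ by $C_\eps(R/r)^{s+\eps}$ discs of radius $r$, for all $r<R$ and $\eps>0$. If $\alpha_2(T_u)\le r$, then $CR/r$ discs suffice.

Otherwise consider the minimal extensions $w$ of $u$ with $\alpha_2(T_w)\le r$, and keep those for which $f_w(K_a)$ meets $B$. They satisfy $\kappa_w\asymp r^{s-1}$ and $|w|-|u|\le C+\log(R/r)$. The number of discs needed for $B\cap f_w(\B)$ is at most
\[
C\min\{r_w,R\}/r\le Cr^{-s}\kappa_w\min\{r_w,R\}.
\]
The words with $r_w\le R$ have $\sum\kappa_wr_w=\sum p_w\le C\kappa_uR$, by \eqref{eq:strip}. The others are bounded itineraries of the line with normal $\theta$ through the centre of $B$. By Corollary~\ref{cor:frostman} they have $\sum\kappa_w\le C_\eps\kappa_u(R/r)^\eps$. Since $\kappa_uR\le CR^s$, the required bound follows.
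\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
We first build an admissible subsystem by the usual proximality argument (compare \cite{AMS}). The transposes are also strongly irreducible and proximal. Let $g=T_u^*$ have a simple dominant eigenvalue, with unit eigenvector $\theta_0$. Its normalised powers converge to a projection $\Pi$ onto $\R\theta_0$.

Let $\Theta$ be a small closed ball of directions about $\theta_0$. Call a word $w$ in the symbols $1,\dots,m$ \emph{good} if it maps $\Theta$ into its interior, contracts angles there by a factor $1/2$, and has $r_w\ge c_0\|T_w\|$ on $\Theta$. For a suitable $c_0>0$, this holds whenever a multiple of $T_w^*$ is close enough to $\Pi$.

By irreducibility and compactness, for each matrix $B\ne0$ there are words $v,v'$ of bounded length with $\|\Pi T_{v'}^*BT_v^*\Pi\|\ge c\|B\|$. So, for a fixed large $k$, every word $w$ has a good extension $u^kvwv'u^k$, of comparable norm. Since $s>1$, the pigeonhole principle gives a set $\cA_0$ of good words of equal length with $\sum_{w\in\cA_0}r_w\ge2$ on $\Theta$.

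The vectors $T_v^*\theta_0$ lying outside $\ker\Pi$ span $\R^d$. Otherwise the orbit of $\theta_0$ would lie in two hyperplanes, and the smallest finite union of subspaces containing it would be invariant. Choose a basis $T_{v_1}^*\theta_0,\dots,T_{v_d}^*\theta_0$ among them. For large $k$ and much larger $k'$, the words $z_j=u^{k'}v_ju^k$ are good, and any vectors chosen from $\Theta z_1,\dots,\Theta z_d$ are independent.

Let $\cA=\cA_0^{k_0}\cup\{z_1^{k_1},\dots,z_d^{k_d}\}$, with exponents that equalise the lengths. Then (A1) and (A3) hold. Lemma~\ref{lem:norm} with $g_i=r_i$ has $\Lambda\ge2$ and gives $\kappa_w\asymp\Lambda^{-|w|}$, which is (A2).

Take $a$ as in Theorem~\ref{thm:C} and Proposition~\ref{prop:stat} for this system, and put
\[
\cU=\{(\theta,x):\theta\in\operatorname{int}\Theta,\ \phi(a,\theta,x)>1/5\}.
\]
This is an open precompact set of hyperplanes. Each $\phi(a,\theta,\cdot)$ is a probability density on $[-2,2]$. So $\cU$ contains an interval of hyperplanes with any given normal in $\operatorname{int}\Theta$, and $\sm\{\ell(\omega)\in\cU\}>0$.

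For $\ell\in\overline\cU$ and all $n$,
\[
1/5\le\phi(a,\ell)=\sum_{|w|=n}\kappa_w(\theta)\phi(a,\ell w)\le C\kappa(W_n(a,\ell)).
\]
By Proposition~\ref{prop:stat}, $\ell w\in\cU$ for some non-empty word $w$. Compactness gives a finite set $\cW$ of non-empty words satisfying the covering condition
\[
\overline\cU\subset\bigcup_{w\in\cW}f_w(\cU).
\]
Also, by irreducibility, proximality and compactness, there is a finite set of words such that every direction is sent into $\operatorname{int}\Theta$ by one of them.

Both properties persist under small perturbations of the affine maps. The first gives each $\ell\in\cU$ an infinite bounded itinerary, so $\ell$ meets the attractor $K$. Given any direction $\theta$, the second provides $v$ with $\theta v\in\operatorname{int}\Theta$. Thus an interval of hyperplanes with normal $\theta$ meets $f_v(K)\subset K$.
\end{proof}

\section{Further Comments and Questions}\label{sec:questions}

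\subsection{Quasi-conformal orbits}
Domination enters Theorem~\ref{thm:A} mainly through Lemma~\ref{lem:fibre}, where the past determines the direction with exponential accuracy. Without domination there can stably be measures of positive entropy with equal Lyapunov exponents \cite{NRR}, and our argument does not apply to them.

\begin{question}
Are the Hausdorff measure and the Assouad dimension as in Theorem~\ref{thm:A} for almost every non-dominated strongly separated planar system with $1<s<2$?
\end{question}

\subsection{Overlaps and higher dimensions}
Theorem~\ref{thm:C} needs no separation, but our bound on the mass of discs does. For transversal self-similar families of dimension below one on the line, overlaps typically force zero measure \cite{PSS}. In dimension $d\ge3$, the analogue of Theorem~\ref{thm:A} would need projections of rank $d-1$, while Lemma~\ref{lem:chain} treats rank one.

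\begin{question}
In the setting of Theorem~\ref{thm:A}, is $\cH^s(K_a)=0$ for almost every $a$ without strong separation? Is $\cH^s(K_a)>0$ for typical dominated strongly separated systems in $\R^d$ with $d-1<s<d$?
\end{question}

\end{document}
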